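\documentclass{amsart}
\usepackage{amssymb}
\title[Non-algebraic classes at the top of the tower]{Non-torsion non-algebraic classes at the top of the Brown--Peterson tower}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C25, 14C15, 55N22, 55R40}
\keywords{classifying space, algebraic cycle, complex cobordism, unramified cohomology}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bp}[1]{BP\langle #1\rangle}
\newcommand{\et}{\textup{\'et}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
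\DeclareMathOperator{\cor}{cor}
\begin{document}

\begin{abstract}
An algebraic class in the cohomology of a classifying space lifts to complex
cobordism. We show that the converse fails even modulo torsion. For every prime
$p\geq 19$, we construct a complex linear algebraic group $G$ and a class in
$MU^{2p+4}(BG)$ whose image in $H^{2p+4}(BG;\Z_{(p)})/\mathrm{torsion}$ is not
algebraic. The degree $2p+4$ is the least possible.
\end{abstract}

\maketitle

\section{Introduction}\label{section:1}

Let $G$ be a complex linear algebraic group. By an approximation of $BG$ we mean
a smooth quasi-projective quotient $U/G$, where $U$ is an open subset of a
representation, $G$ acts freely on $U$, and the complement of $U$ has large
codimension. Using these varieties, Totaro \cite{Tot99} defined the Chow groups
of $BG$ and the cycle map
\[
\mathrm{cl}\colon CH^iBG\to H^{2i}(BG;\Z).
\]
A class is algebraic if it lies in the image of this map. It is algebraic modulo
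torsion if it is the sum of an algebraic class and a torsion class.

The first non-algebraic classes, due to Atiyah and Hirzebruch \cite{AH62}, are
torsion classes. Classes that remain non-algebraic modulo torsion were found by
Pirutka and Yagita \cite{PY15}, Kameko \cite{Kam15} and Antieau \cite{Ant16}.
In \cite{Qui16}, Quick carried the problem over to the Brown--Peterson tower
\[
BP\to\cdots\to\bp{m}\to\cdots\to\bp{1}\to\bp{0}=H\Z_{(p)},
\]
where a class is called algebraic if it comes from the corresponding motivic
theory. He obtained torsion examples at each level. In \cite{Kam17}, Kameko
obtained non-torsion examples at each level for $p=2$, from classes that lift to
$\bp{m}$ and no further.

All of these examples have the same explanation. By a theorem of Totaro
\cite{Tot97,Tot99}, the cycle map factors through
\begin{equation}\label{eq:totaro}
CH^*BG\to MU^*(BG)\otimes_{MU^*}\Z ,
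\end{equation}
so a class which stops somewhere in the tower cannot be algebraic. One would
like to know whether this is the only obstruction, at least modulo torsion. If it
were, the Chow ring of $BG$ modulo torsion could be computed by topology alone.
The answer is measured by the group
\[
Z^i(G)=\frac{\mathrm{Im}\,\bigl(MU^{2i}(BG)\to H^{2i}(BG;\Q)\bigr)}
{\mathrm{Im}\,\bigl(CH^iBG\to H^{2i}(BG;\Q)\bigr)} ,
\]
which is finite and killed by $(i-1)!$ \cite[Theorem 3.3]{Tot99}. For projective
varieties the analogous group can be nonzero, by Koll\'ar's examples (see
\cite{SV05}). Those examples depend on degenerating a very general hypersurface,
whereas $BG$ has no moduli.

In this paper, we show that there is a further obstruction on $BG$.

\begin{theorem}\label{theorem:1.1}
Let $p\geq 19$ be a prime number. There exists a complex linear algebraic group
$G$, the semidirect product of a torus and a group of order $p^{18}$, such that
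$Z^{p+2}(G)$ has an element of order $p$. Thus there is a class in
$H^{2p+4}(BG;\Z)$ which lifts to $MU^{2p+4}(BG)$ and is not algebraic modulo
torsion.
\end{theorem}

Before drawing a consequence, we check that the codimension cannot be lowered.
We write $\bar w$ for the image of a cobordism class $w$ in rational cohomology.
For a smooth quasi-projective variety $X$, let $\Fil^jK_0(X)$ be the filtration by
codimension of support. We use the following standard facts; see
\cite[Examples 15.1.5 and 15.3.6]{Ful98} and \cite{GS87}. There is a surjection
$CH^jX\to \Fil^j/\Fil^{j+1}$, compatible with pull-backs and proper push-forwards.
We say that $\xi\in\Fil^j$ represents $z\in CH^jX$ if their images agree. In
that case $c_j(\xi)=(-1)^{j-1}(j-1)!\,z$, and the Chern character $\ch_j(\xi)$ is
the class of $z$. The Adams operation $\psi^k$ acts on $\Fil^j/\Fil^{j+1}$ as $k^j$.
Chern characters are always taken in rational cohomology.

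\begin{proposition}\label{proposition:1.2}
Let $G$ be a complex linear algebraic group and $p$ any prime number. If
$i\leq p+1$, then $Z^i(G)$ has no element of order $p$.
\end{proposition}

\begin{proof}
Since $(i-1)!$ kills $Z^i(G)$, we may assume $i=p+1$. Let $w\in MU^{2i}(BG)$. Its
image in $K^0(BG)$ vanishes on the $(2i-1)$-skeleton and has $\ch_i=\bar w$. By the
completion theorem \cite{AS69}, this image agrees on a large skeleton with a
virtual representation $\xi$. The cycle map of $BG$ is injective in codimensions
$1$ and $2$ (\cite[Section 3]{Tot99}, \cite[Lemma 15.1]{Tot14}). Hence $c_1(\xi)$ and
$c_2(\xi)$ vanish in the Chow ring, and $\xi\in\Fil^3K_0(X)$ for an approximation $X$.
Let $k$ be a primitive root modulo $p$. Then $\prod_{j=3}^{p}(\psi^k-k^j)\,\xi$ lies
in $\Fil^{p+1}$. So $\prod_{j=3}^p(k^{p+1}-k^j)\,\bar w$ is the class of a cycle, and the
coefficient is prime to $p$.
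\end{proof}

Let $\rho_m\colon BP\to\bp{m}$ be the projection.

\begin{corollary}\label{corollary:1.3}
Let $p\geq 19$. The following conditions on an integer $i$ are equivalent.
\begin{itemize}
\item[(1)] There exist a complex linear algebraic group $G$ and $v\in BP^{2i}(BG)$
such that, for every $m\geq 0$, the class $\rho_m(v)$ is not algebraic modulo torsion.
\item[(2)] There exists $G$ such that $Z^i(G)$ has an element of order $p$.
\item[(3)] $i\geq p+2$.
\end{itemize}
\end{corollary}

\begin{proof}
If $\rho_m(v)$ is algebraic modulo torsion, so is $\rho_0(v)$. After localization
at $p$, the theories $MU$ and $BP$ have the same image in cohomology. Hence (1)
and (2) are equivalent. The projective bundle formula gives
$Z^i(G\times\Gm)=\bigoplus_{j\leq i}Z^j(G)$. So (2) and (3) are equivalent by
Theorem~\ref{theorem:1.1} and Proposition~\ref{proposition:1.2}.
\end{proof}

Totaro conjectured in \cite{Tot99} that \eqref{eq:totaro} is a $p$-local isomorphism
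whenever $MU^*(BG)_{(p)}$ is concentrated in even degrees. By
Theorem~\ref{theorem:1.1}, one cannot drop this hypothesis at the price of
discarding the odd degree classes and all torsion. We do not claim that our
group satisfies the hypothesis, and we do not settle the conjecture itself. We
also leave open the cases of connected groups and of primes below $19$.

The proof gives projective examples as well.

\begin{theorem}\label{theorem:1.4}
Let $p\geq19$. There exist a smooth projective unirational complex variety $Y$ of
dimension at most $19p-5$ and a class $v\in BP^{2p+4}(Y(\C))$ such that a nonzero
multiple of $\rho_0(v)$ is algebraic, but no $\rho_m(v)$ is algebraic modulo torsion.
\end{theorem}

The class is obtained from a degree $4$ cohomological invariant $\iota$ of $G$. This
invariant gives a homologically trivial cycle of codimension $3$, and our class is
the leading term of the Chern character of a $K$-theory element representing that
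cycle. The class lifts to cobordism because $\iota$ is unramified over a field of
small transcendence degree. If it were algebraic modulo torsion, $\iota$ would
extend to a larger torus, and we exhibit a torsor which rules this out.

The use of central extensions to make classes unramified goes back to Saltman
\cite{Sal84} and Bogomolov \cite{Bog87}. Invariants of tori are studied through
their classifying spaces by Blinstein and Merkurjev \cite{BM13} and, in degree $4$,
by Demarche and Long \cite{DL25}. To see that $\iota\neq0$, we use differential forms
at a $p$-adic place. This idea is due to Bloch and Esnault \cite{BE96}, and Diaz
\cite{Dia19} applied it to the integral Hodge conjecture. Our Lemma~\ref{lemma:3.1}
is an explicit instance of the non-vanishing results of Farb, Kisin and Wolfson
\cite{FKW21}, for which we give an elementary proof.

The plan of the paper is the following. In Section~\ref{section:2}, we define $G$ and
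$\iota$. In Section~\ref{section:3}, we prove Lemmas~\ref{lemma:3.1} and
\ref{lemma:3.2}, which provide the torsor just mentioned. In
Section~\ref{section:4}, we construct the cobordism class and deduce
Theorems~\ref{theorem:1.1} and \ref{theorem:1.4} from
Proposition~\ref{proposition:4.2}. That proposition is proved in
Section~\ref{section:5}.

\section{The group and its invariant}\label{section:2}

In this section, we define the group $G$ and show that it has an unramified
invariant of degree $4$.

From now on, $p\geq 19$. We fix a positive primitive root $k$ modulo $p$ and a
negative integer $\varepsilon$ which is not a square modulo $p$. All fields contain
$\C$, and we identify $\mu_p$ with $\Z/p$ and $\Q/\Z(j)$ with $\Q/\Z$. For a field $F$
with absolute Galois group $\Gamma_F$, we put $H^n(F)=H^n(\Gamma_F,\Z/p)$. We write
$H^1(F)=F^\times/F^{\times p}$ additively and cup products by juxtaposition. By the
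norm residue theorem \cite{Voe11}, $H^n(F)=K_n^M(F)/p$, and this group injects into
$H^n(F,\Q/\Z)$. If a finite group acts on an algebraic group $S$ and $r$ is a
continuous homomorphism from $\Gamma_F$ to that finite group, then $S_r$ denotes the
twisted form of $S$ over $F$.

First, we construct a torus. Let $V=(\Z/p)^2$, with coordinates $a,b\colon V\to\Z/p$.
Let $A$ be the $\Z/p$-vector space with basis $f,g$ and trivial $V$-action. Let
\[
M=\Z e_1\oplus\Z e_2\oplus\Z e_3\oplus A,
\]
where $\gamma\in V$ acts by
\[
\gamma e_1=e_1+b(\gamma)f,\quad \gamma e_2=e_2+a(\gamma)g,\quad
\gamma e_3=e_3+(a+b)(\gamma)(f+g).
\]
Let $D$ be the diagonalizable group with character group $M$. There is an exact
sequence
\[
1\longrightarrow \Gm^3\longrightarrow D\xrightarrow{\ (f,g)\ }\mu_p^2\longrightarrow 1,
\]
and $V$ acts trivially on the outer terms. Its connecting homomorphism sends a pair
of degree $1$ classes $(f,g)$, up to sign, to
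\begin{equation}\label{eq:boundary}
\bigl(\,bf,\ ag,\ (a+b)(f+g)\,\bigr),
\end{equation}
viewed with coefficients in $\Gm^3$. This holds in the cohomology of any subgroup
of $V$, and in the Galois cohomology of any twisted form.

Write $M=P_0/M'$ with $P_0$ a finitely generated free $\Z[V]$-module. Embed $M'$ in the
free $\Z[V]$-module $P=M'\otimes\Z[V]$ by $x\mapsto x\otimes\sum_\gamma\gamma$. Let $L$ be
the push-out of $P_0\leftarrow M'\to P$. It is torsion-free, being an extension of
$P/M'$ by $P_0$, and there is an exact sequence
\begin{equation}\label{eq:L}
0\to P\to L\to M\to 0 .
\end{equation}
Let $T\supset D$ be the torus with character group $L$.

Let $T_0$ be the diagonal torus of $SL_p$, with character group
\[
J=(\Z t_0\oplus\cdots\oplus\Z t_{p-1})/(t_0+\cdots+t_{p-1}).
\]
Let $V$ act by $\gamma t_i=t_{i+a(\gamma)}$. Since
$\mathrm{Ext}^1_{\Z[V]}(J,P)=H^1(V,\Hom(J,P))=0$, the map $J\to M$ sending every $t_i$ to $f$
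lifts to a $V$-map $J\to L$. We denote the image of $t_i$ by $\lambda_i$. Thus we have a
$V$-equivariant homomorphism $T\to T_0$, whose restriction to $D$ is the scalar
matrix $f$.

Next, we define $G$. Let $a,a',b_i,b_i'$ $(i=1,2,3)$ be coordinates on $(\Z/p)^8$. Let
$H$ be the central extension of $(\Z/p)^8$ by $(\Z/p)^{10}$ whose extension classes are
\begin{equation}\label{eq:R1}
aa',\quad b_ib_i',\quad (a+b_i)(a'+b_i'),\quad (a+b_i')(a'+\varepsilon b_i)
\qquad (i=1,2,3).
\end{equation}
A homomorphism $\Gamma_F\to(\Z/p)^8$ lifts to $H$ if and only if these ten products
vanish in $H^2(F)$. Let $T_i$ be the torus $T$, with $H$ acting through
$(a,b_i)\colon H\to V$. We put
\[
G=(T_1\times T_2\times T_3)\rtimes H .
\]

A $G$-torsor over $F$ is given by a homomorphism $r\colon\Gamma_F\to H$ together with
classes $\theta_i\in H^1(F,T_{i,r})$, up to conjugation by $H$. The homomorphism $r$
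gives classes $a,a',b_i,b_i'\in H^1(F)$. By \eqref{eq:L} and Hilbert's Theorem 90,
twisted forms of $T/D$ have trivial $H^1$. So $\theta_i$ is induced from the
corresponding twisted form of $D$. A choice of such a reduction gives classes
$f_i,g_i\in H^1(F)$. By \eqref{eq:boundary}, the nine products
\begin{equation}\label{eq:R2}
b_if_i,\quad ag_i,\quad (a+b_i)(f_i+g_i)\qquad (i=1,2,3)
\end{equation}
vanish in $H^2(F)$.

\begin{proposition}\label{proposition:2.1}
The class
\[
\iota=af_1f_2f_3\in H^4(F)
\]
depends only on the $G$-torsor. It vanishes if some $\theta_i$ is trivial.
\end{proposition}

\begin{proof}
Conjugation by $H$ does not change $a$ or $f_i$. Let $F_a$ be the \'etale algebra of
degree $p$ defined by $a$. Then $T_{0,r}$ is its norm one torus, and the image of
$\theta_i$ in $H^1(F,T_{0,r})=F^\times/N(F_a^\times)$ is the class of $f_i$. So $\theta_i$
determines $f_i$ up to a norm from $F_a$, and the product of $a$ with such a norm is
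zero.
\end{proof}

Finally, we show that $\iota$ is unramified over a small subfield. Here unramified
means that the residue vanishes at every discrete valuation trivial on $\C$. By
Bloch and Ogus \cite{BO74}, such a class lies in $H^0(X,\mathcal H^4(\Z/p))$ for every
smooth model $X$ of the field.

\begin{proposition}\label{proposition:2.2}
Suppose that $a,a',b_i,b_i',f_i,g_i\in H^1(F)$ and that the products \eqref{eq:R1} and
\eqref{eq:R2} vanish.
\begin{itemize}
\item[(1)] The class $af_1f_2f_3$ is unramified.
\item[(2)] These fourteen classes come from classes with the same property over a
subfield $F_0$, finitely generated over $\C$, of transcendence degree at most $19p-5$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) We begin with linear algebra. Let $a,a',b,b',f,g$ be vectors in $(\Z/p)^2$ for
which \eqref{eq:R1} and \eqref{eq:R2} vanish, with the index $i$ dropped and the
product read as the determinant. We claim that $\det(a,f)=0$.

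Suppose that $\det(a,b)\neq0$. The first three relations give $a'=\mu a$ and $b'=\mu b$
for some $\mu\in\Z/p$. The fourth gives $\mu^2=\varepsilon$, which is impossible. So
$\det(a,b)=0$. Now suppose that $\det(a,f)\neq0$. Since $\det(b,f)=0$ as well, $b=0$.
Then $\det(a,g)=\det(a,f+g)=0$, a contradiction. This proves the claim.

We may replace $F$ by a completion $F'((t))$. Write each $x\in H^1(F)$ as
$x=x^0+\nu(x)\,(t)$, with $x^0\in H^1(F')$ and $\nu(x)\in\Z/p$. The residue of $xy$ is
$\nu(x)y^0-\nu(y)x^0$. For a linear form $\ell$ on $H^1(F')$, the claim applies to the
vectors $(\nu(x),\ell(x^0))$. As $\ell$ is arbitrary, we get
\[
\nu(a)f_i^0=\nu(f_i)a^0\qquad (i=1,2,3).
\]
If $\nu(a)\neq0$, then $f_1$ is a multiple of $a$, and $\iota=0$. If $a=0$, then $\iota=0$.
In the remaining case, $\nu(a)=0$ and $a^0\neq0$. Then all $\nu(f_i)$ vanish, and so does
the residue of $\iota$.

(2) Choose representatives in $F^\times$ of the fourteen classes. Each of the nineteen
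relations says that a monomial $y$ in these representatives is a norm from
$F[s]/(s^p-x)$, where $x$ is another monomial. So
\[
y=N(z_0+z_1s+\cdots+z_{p-1}s^{p-1})
\]
for some $z_j\in F$. This equation is monic in $z_0$. Let $F_0$ be generated by the
representatives and all the $z_j$. Its transcendence degree is at most
$14+19(p-1)=19p-5$.
\end{proof}

\section{Lemmas}\label{section:3}

In this section, we prove two lemmas for use in Section~\ref{section:5}. Together,
they give a $G$-torsor with $\iota\neq0$ for which $\theta_1$ becomes trivial in a certain
torus $T'$ containing $T$.

\begin{lemma}\label{lemma:3.1}
There exist a field $K$, finitely generated over $\C$, and a homomorphism
$r\colon\Gamma_K\to H$ such that $ab_1b_2b_3\neq0$ in $H^4(K)$.
\end{lemma}

\begin{proof}
Let $\mathcal O=\Z[\sqrt\varepsilon]$, let $E$ be the elliptic curve $\C/\mathcal O$, and let
$K=\C(E^4)$. Denote the projections by $\mathrm{pr}_0,\dots,\mathrm{pr}_3$. Choose
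$0\neq x\in H^1(E;\Z/p)$, put $x'=(\sqrt\varepsilon)^*x$, and let
\[
a=\mathrm{pr}_0^*x,\quad a'=\mathrm{pr}_0^*x',\quad
b_i=\mathrm{pr}_i^*x,\quad b_i'=\mathrm{pr}_i^*x' .
\]
The products \eqref{eq:R1} are the pull-backs of $xx'$ along the surjections
\[
\mathrm{pr}_0,\quad \mathrm{pr}_i,\quad \mathrm{pr}_0+\mathrm{pr}_i,\quad
\mathrm{pr}_0+\sqrt\varepsilon\,\mathrm{pr}_i .
\]
They vanish in $H^2(K)$ because $H^2(\C(E))=0$. Hence $r$ exists.

To prove the non-vanishing, we choose a field isomorphism $\C\cong\C_p$. Let $\nu$ be
the resulting valuation, with $\nu(p)=1$, and $R$ its ring. Put $\delta=1/(p^2-1)$.
Let $\pi\colon E'\to E$ be the isogeny of degree $p$ defined by $x$, and $\hat\pi$ its
dual. Having complex multiplication, $E$ and $E'$ have good reduction. On each of
them, we write $z$ for a parameter of the formal group over $R$. By Weierstrass
preparation, an isogeny $\alpha$ whose kernel lies in the formal group is given by
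\begin{equation}\label{eq:weier}
\alpha(z)=u(z)\prod_{Q\in\mathrm{Ker}\,\alpha}(z-z(Q)),\qquad u\in R[[z]]^\times .
\end{equation}

Some nonzero point of $E[p]$ lies in the formal group. The elements of $\mathcal O$
prime to $p$ act on the formal group by automorphisms. They act transitively on
$E[p]-\{0\}$, since $\mathcal O/p$ is a field. So $E[p]$ lies in the formal group, and
$\nu(z(Q))$ is constant on $E[p]-\{0\}$. Differentiating \eqref{eq:weier} for $\alpha=p$,
we find that this constant is $\delta$. Now $\mathrm{Ker}\,\pi=\hat\pi(E[p])$, and
$z(Q_1)-z(Q_2)$ has the same valuation as $z(Q_1-Q_2)$. So \eqref{eq:weier} for
$\hat\pi$ gives
\[
\nu(z(Q))=p\delta\qquad (0\neq Q\in\mathrm{Ker}\,\pi).
\]
Let $\omega$, $\omega'$ be the invariant differentials on $E$, $E'$ equal to $dz$ at the
origin. Then \eqref{eq:weier} for $\pi$ gives $\pi^*\omega=\eta\,\omega'$ with
$\nu(\eta)=(p-1)p\delta$.

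For each of $E$, $E'$ and $E^4$, the local ring at the generic point of the special
fibre is a valuation ring. Its valuation extends $\nu$ and has the same value group.
Write $\C(E')=\C(E)(\chi)$, where $\varphi=\chi^p\in\C(E)$ represents $x$ and
$\nu(\chi)=0$. Let $0\neq Q\in\mathrm{Ker}\,\pi$ and $t=z(Q)$. Translation by $Q$ multiplies
$\chi$ by a primitive $p$-th root of unity $\zeta$. Modulo $t^2$, it is the
infinitesimal automorphism $1+t\partial$, where $\partial$ is the vector field dual to
$\omega'$. Hence
\[
\zeta-1\equiv t\,\partial\chi/\chi\pmod{t^2}.
\]
Since $\nu(\zeta-1)=(p+1)\delta<2p\delta$, we obtain $\nu(\partial\chi/\chi)=\delta$. Therefore
$d\log\varphi=h\omega$, where $h=p\eta^{-1}\partial\chi/\chi$ has valuation
\[
\nu(h)=1-(p-1)p\delta+\delta=p\delta .
\]

Every element of $K^\times$ is a constant times a unit of the valuation ring $R_K$ of
$K$. So the homomorphism $d\log\colon K_4^M(K)\to\Omega^4_{K/\C}$ takes values in
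$R_K\cdot\bigwedge_i\mathrm{pr}_i^*\omega$. On the symbol
$\{\mathrm{pr}_0^*\varphi,\dots,\mathrm{pr}_3^*\varphi\}$, the coefficient has valuation
$4p\delta<1$. Thus this symbol is not divisible by $p$, that is, $ab_1b_2b_3\neq0$.
\end{proof}

Next, let $I\subset\Z[L]$ be the augmentation ideal, so that $I^j/I^{j+1}=\Sym^jL$. We put
\[
L'=I/I^{p+1}.
\]
It is a lattice, and it maps onto $L$ by $[\lambda]-1\mapsto\lambda$. Let $T'\supset T$ be the
torus with character group $L'$.

Since $p$ is odd, the classes \eqref{eq:boundary} vanish for $(f,g)=(b,a)$. So there is
a cocycle
\[
\sigma\colon V\to D(\C)\subset T(\C),\qquad f\sigma=b,\quad g\sigma=a .
\]

\begin{lemma}\label{lemma:3.2}
For every field $F$ and every $r\colon\Gamma_F\to V$, the class $r^*\sigma\in H^1(F,T_r)$ maps
to zero in $H^1(F,T'_r)$.
\end{lemma}

We deduce Lemma~\ref{lemma:3.2} from Proposition~\ref{proposition:3.3} below. For a
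homomorphism $s$ from a finite group to $\Z/p$, we denote its integral Bockstein by
$y_s$. Let $N=\lambda_0\cdots\lambda_{p-1}\in(\Sym^pL)^V$.

\begin{proposition}\label{proposition:3.3}
The class $y_aN$ is nonzero in $H^2(V,\Sym^pL)$.
\end{proposition}

\begin{proof}
The map $T\to T_0$ and the cyclic permutation matrices define a representation $W$ of
$T\rtimes V$ with weights $\lambda_i$. Let
\[
e=y_a\,c_p(W)\in H^{2p+2}(B(T\rtimes V);\Z).
\]
For a subgroup $V'\subset V$ and a cocycle $\tau\colon V'\to D(\C)$, let
$\hat\tau\colon V'\to T\rtimes V$ be the graph. The representation $\hat\tau^*W$ is the sum of the
characters $f\tau+ia$, $i\in\Z/p$. Hence
\begin{equation}\label{eq:euler}
\hat\tau^*e=y_ay_{f\tau}^p-y_a^py_{f\tau}.
\end{equation}

Consider the Leray--Serre spectral sequence, with $E_2^{s,2j}=H^s(V,\Sym^jL)$ and zero
odd rows. The class $e$ has filtration at least $2$ and is represented by $y_aN$.
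Suppose that $y_aN=0$. Then $e$ has filtration at least $4$. Let $\psi$ be the
endomorphism of $T\rtimes V$ which is the $k$-th power on $T$ and the identity on $V$. It
acts on $E_2^{s,2j}$ as $k^j$. So
\[
e'=\prod_{j=2}^{p-1}(\psi^*-k^j)\,e
\]
has filtration at least $2p$. The right side of \eqref{eq:euler} is linear in $\tau$, and
$\psi\hat\tau$ is the graph of $k\tau$. Therefore $\hat\tau^*e'=n\,\hat\tau^*e$, where
$n=\prod_{j=2}^{p-1}(k-k^j)$ is prime to $p$.

There is a tautological class in $H^2(B(T\rtimes V);\Hom(L,\Z))$ which restricts to the
identity of $L$ on $BT$ and to zero on $BV$. Its pull-back along $\hat\tau$ is the class of
$\tau$ in $H^1(V',T(\C))=H^2(V',\Hom(L,\Z))$, up to sign. Since $e'$ has filtration at least
$2p$ and vanishes on $BV$, it is the product of the tautological class with some
$t\in H^{2p}(V,L)$. So, for all $V'$ and $\tau$,
\begin{equation}\label{eq:linear}
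n\,\hat\tau^*e=\pm\, t\cup\tau\quad\text{in } H^{2p+1}(V',\C^\times)=H^{2p+2}(V',\Z).
\end{equation}

As $\tau$ takes values in $D$, only the image of $t$ in $H^{2p}(V,M)$ matters. The group
$H^{2p}(V,\Z)$ consists of the forms of degree $p$ in $y_a,y_b$ over $\Z/p$. The
connecting map
\[
H^{2p}(V,M/A)=H^{2p}(V,\Z)^3\to H^{2p+1}(V,\Z/p)\otimes A
\]
is given by multiplication by the three tensors
\begin{equation}\label{eq:tensors}
b\otimes f,\quad a\otimes g,\quad (a+b)\otimes(f+g).
\end{equation}
They are linearly independent, so this map is injective. Hence the image of $t$
comes from an element $h_1\otimes f+h_2\otimes g$ of $H^{2p}(V,\Z/p)\otimes A$. Then $t\cup\tau$ is the
Bockstein of $h_1\cdot f\tau+h_2\cdot g\tau$. Modulo $p$ and nilpotent elements, it equals
\[
h_1'\,y_{f\tau}+h_2'\,y_{g\tau},
\]
where $h_i'$, the polynomial part of $h_i$, is a form of degree $p$ in $y_a,y_b$.

Let $V'$ have order $p$. Then \eqref{eq:euler} is zero. Moreover, $f\tau$ and $g\tau$ can be
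prescribed arbitrarily, because $H^2(V',\C^\times)=0$. By \eqref{eq:linear}, $h_1'$ and
$h_2'$ vanish on $V'$. There are $p+1$ such subgroups, so $h_1'=h_2'=0$. Taking $V'=V$
and $\tau=\sigma$, we conclude that $y_ay_b^p-y_a^py_b$ is nilpotent modulo $p$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:3.2}]
First, we show that $H^1(V,L')\to H^1(V,L)$ is zero. By \eqref{eq:L}, we have
$H^1(V,L)=H^1(V,M)$. This is the quotient of $H^1(V,\Z/p)\otimes A$ by the tensors
\eqref{eq:tensors}. So it has order $p$ and is generated by $u=a\otimes f$. We must show
that $u$ has nonzero boundary in $H^2(V,I^2/I^{p+1})$.

The class $u$ comes from the class in $H^1(\Z/p,J)$ of the cocycle sending the
generator to $t_0$. Let $I_J\subset\Z[J]$ be the augmentation ideal and $x_i=[t_i]-1$. The
group $H^2(\Z/p,I_J^2/I_J^{p+1})$ is the group of invariants modulo norms, and the
boundary of this cocycle is $\sum x_i$. Expand the relation $\prod(1+x_i)=1$. The
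elementary symmetric functions of degrees $2,\dots,p-1$ are norms from $I_J^2$, so
$\sum x_i\equiv-\prod x_i$. Thus the boundary of $u$ is the image of $\pm y_aN$ under
\[
H^2(V,\Sym^pL)\to H^2(V,I^2/I^{p+1}).
\]
This map is injective. Indeed, let $\psi$ be induced by multiplication by $k$ on $L$.
Then $\prod_{j=2}^{p-1}(\psi-k^j)$ kills $H^1(V,I^2/I^p)$ and acts invertibly on
$H^2(V,\Sym^pL)$. So the boundary of $u$ is nonzero by Proposition~\ref{proposition:3.3}.

Next, let $\Pi=\Z^2$ act through $\Pi/p\Pi=V$. By Poincar\'e duality for $\Pi$, the cup
product gives isomorphisms
\[
H^1(\Pi,\Hom(L',C))\cong\Hom(H^1(\Pi,L'),C)\qquad (C=\C,\ \C^\times).
\]
The torsion subgroup of $H^1(\Pi,L')$ is $H^1(V,L')$, by the inflation-restriction
sequence. By the first step, the homomorphism $H^1(\Pi,L')\to\C^\times$ defined by $\sigma$
kills this subgroup. So it lifts to $\C$. That is, the class of $\sigma$ in
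$H^1(\Pi,T'(\C))$ is the exponential of an element of
\[
H^1(\Pi,\Hom(L',\C))=\Hom(\Pi,\Hom(L',\C)^V).
\]
Hence $\sigma$ is cohomologous in $T'(\C)$ to a homomorphism from $\Pi$ to the identity
component $S$ of $(T')^V$. Both $\sigma$ and all coboundaries vanish on $p\Pi$. So this
homomorphism factors through $V$, and it is cohomologous to $\sigma$ as a cocycle on $V$.
It follows that the image of $r^*\sigma$ in $H^1(F,T_r')$ comes from $H^1(F,S_r)$. This
group is zero, since $S_r$ is a split torus.
\end{proof}

\section{The cobordism class}\label{section:4}

In this section, we pass from the invariant $\iota$ to a cobordism class.

For a smooth variety $X$ over a field containing $\C$, there is an exact sequence
\begin{equation}\label{eq:kahn}
H^5_{\et}(X,\Z(3))\to H^0(X,\mathcal H^4(\Q/\Z))\xrightarrow{\ d\ }CH^3X\to H^6_{\et}(X,\Z(3));
\end{equation}
see \cite[Remarques 2.10]{Kah12}. It comes from the comparison of motivic cohomology
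with \'etale motivic cohomology, and it is compatible with pull-backs, including
extensions of the base field. The $p$-adic cycle map factors through the last arrow.
So, over $\C$, the image under $d$ of a class killed by $p$ vanishes in $H^6(X(\C);\Z)$.

The topological input is the following proposition. It is the reason for the
assumption $p\geq19$, which gives
\begin{equation}\label{eq:bound}
19p-5\leq p^2+p+1 .
\end{equation}

\begin{proposition}\label{proposition:4.1}
Let $Y$ be a smooth projective complex variety of dimension at most $p^2+p+1$.
Suppose that $c\in CH^3Y$ vanishes in $H^6(Y(\C);\Z)$. Then there exist an integer $n$
prime to $p$, an element $\kappa\in\Fil^3K_0(Y)$ representing $nc$, and a class
$w\in MU^{2p+4}(Y(\C))$ such that
\begin{equation}\label{eq:ch}
\ch_j(\kappa)=0\quad(j<p+2),\qquad \ch_{p+2}(\kappa)=\bar w .
\end{equation}
\end{proposition}

\begin{proof}
Let $\kappa_0$ represent $c$. By \cite{AH62}, its class in $K^0(Y(\C))$ has skeletal
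filtration at least $6$, and it is represented in the Atiyah--Hirzebruch spectral
sequence by the cohomology class of $c$. Hence it has filtration at least $8$. The
operation $\psi^k$ acts as $k^j$ on the graded piece of filtration $2j$. So
\[
\kappa=\prod_{j=4}^{p+1}(\psi^k-k^j)\,\kappa_0
\]
has skeletal filtration at least $2p+4$. It represents $\prod_{j=4}^{p+1}(k^3-k^j)\,c$, and
the coefficient is prime to $p$.

It follows that $\kappa$ lifts to the connective $K$-theory group $ku^{2p+4}(Y(\C))$. Its
Chern character begins with the rational cohomology class of the lift. The
spectrum $\bp{1}$ is the bottom summand of $ku_{(p)}$ \cite{JW73}. So $\ch_{p+2}(\kappa)$ is
the image of a class in $\bp{1}^{2p+4}(Y(\C))$. The fibre of $BP\to\bp{1}$ has no homotopy
below degree $2p^2-2$. Therefore the obstructions to lifting this class to $BP$ lie in
cohomology of degree at least
\[
(2p+4)+(2p^2-1)>2\dim Y,
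\]
and they vanish. Finally, $BP$ is a summand of $MU_{(p)}$. After multiplying $\kappa$ by an
integer prime to $p$, we obtain $w$.
\end{proof}

Now, let $G$ be the group of Section~\ref{section:2}. Let $X=U/G$ be an approximation
of $BG$ such that the complement of $U$ has codimension greater than $p+3$. By
Proposition~\ref{proposition:2.2}~(1), the value of $\iota$ on the generic fibre of
$U\to X$ defines a class $\iota_X\in H^0(X,\mathcal H^4(\Q/\Z))$. The obstruction to
algebraicity is the following statement.

\begin{proposition}\label{proposition:4.2}
Suppose that $\xi\in\Fil^3K_0(X)$ represents $n\,d(\iota_X)$, where $n$ is prime to $p$. Then
$\ch_j(\xi)\neq0$ for some $j\leq p+2$.
\end{proposition}

Assuming this, we prove the theorems.

\begin{proof}[Proof of Theorem~\ref{theorem:1.1}]
By Landweber's theorem (\cite{Lan72}; see \cite[Lemma 2.2]{Tot99}), a cobordism class on
a given skeleton of $BG$ extends to $BG$ as soon as it extends to a certain larger
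skeleton. So we may choose $X$ such that $MU^{2p+4}(BG)$ and $MU^{2p+4}(X(\C))$ have the
same image in $H^{2p+4}(BG;\Q)=H^{2p+4}(X(\C);\Q)$.

We apply Proposition~\ref{proposition:2.2}~(2) to the generic torsor over $F=\C(X)$.
Let $Y$ be a smooth projective model of $F_0$. By
Proposition~\ref{proposition:2.2}~(1) for $F_0$, the product $af_1f_2f_3$ defines a class
$\iota_Y\in H^0(Y,\mathcal H^4(\Q/\Z))$ killed by $p$. By \eqref{eq:bound},
Proposition~\ref{proposition:4.1} applies to $d(\iota_Y)$. It gives $n$, $\kappa_Y$ and $w_Y$.

Resolve the rational map from $X$ to $Y$ by morphisms
\[
X\xleftarrow{\ \pi\ }\tilde X\xrightarrow{\ \varphi\ }Y,
\]
with $\tilde X$ smooth and $\pi$ projective and birational. The classes $\pi^*\iota_X$ and
$\varphi^*\iota_Y$ agree at the generic point, so they are equal. Hence
\[
d(\iota_X)=\pi_*\pi^*d(\iota_X)=\pi_*\varphi^*d(\iota_Y).
\]
Let
\[
\kappa=\pi_*\varphi^*\kappa_Y\in\Fil^3K_0(X),\qquad w=\pi_*\varphi^*w_Y\in MU^{2p+4}(X(\C)).
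\]
Then $\kappa$ represents $n\,d(\iota_X)$. By the Grothendieck--Riemann--Roch theorem, $\kappa$
and $w$ satisfy \eqref{eq:ch}.

Suppose that $m\bar w$ is the class of a cycle $z\in CH^{p+2}X$, with $m$ prime to $p$. Let
$\kappa_z\in\Fil^{p+2}K_0(X)$ represent $z$. Then $\xi=m\kappa-\kappa_z$ represents $mn\,d(\iota_X)$, and
$\ch_j(\xi)=0$ for all $j\leq p+2$. This contradicts Proposition~\ref{proposition:4.2}.
So the order of $\bar w$ in $Z^{p+2}(G)$ is divisible by $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:1.4}]
The variety $Y$ above is dominated by $U$, so it is unirational. Let $v$ be the image
of $w_Y$ in $BP^{2p+4}(Y(\C))$. Since $\bar w_Y=\ch_{p+2}(\kappa_Y)$, a nonzero multiple of
$\rho_0(v)$ is algebraic. If some $\rho_m(v)$ were algebraic modulo torsion, a
prime-to-$p$ multiple of $\bar w_Y$ would be the class of a cycle. The same would hold
for $\bar w=\pi_*\varphi^*\bar w_Y$, which we have just excluded.
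\end{proof}

\section{Proof of Proposition~\ref{proposition:4.2}}\label{section:5}

In this section, we restrict to tori over the field $K$ of Lemma~\ref{lemma:3.1}.
First, we describe their invariants in terms of cycles.

Let $S$ be a torus over $K$, with character group $\hat S$. We denote by $BS$ an
approximation over $K$. The terms of \eqref{eq:kahn} for $BS$ do not depend on the
approximation, and they are contravariant in $S$. By a theorem of Rost and Totaro
\cite[Part 1, Appendix C]{GMS03}, evaluation on the generic torsor identifies
$H^0(BS,\mathcal H^4(\Q/\Z))$ with the group $\Inv^4(S)$ of natural transformations
$H^1(F,S)\to H^4(F,\Q/\Z)$ on fields $F\supset K$.

Suppose that $S=S_1\times S_2\times S_3$. Let $q_i$ be the endomorphism of $S$ which is
trivial on $S_i$ and the identity on the other two factors. Then
\[
\Delta=(1-q_1^*)(1-q_2^*)(1-q_3^*)
\]
is an idempotent acting on \eqref{eq:kahn}. The group $\Delta\Inv^4(S)$ consists of the
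invariants which vanish whenever one of the three torsors is trivial. Moreover,
\begin{equation}\label{eq:delta}
\Delta\Sym^j\hat S=0\quad(j\leq2),\qquad
\Delta\Sym^3\hat S=\hat S_1\otimes\hat S_2\otimes\hat S_3 .
\end{equation}

\begin{lemma}\label{lemma:5.1}
The sequence
\[
0\to\Delta\Inv^4(S)\xrightarrow{\ d\ }\Delta CH^3BS\to\hat S_1\otimes\hat S_2\otimes\hat S_3
\]
is exact, where the last map is extension of scalars to $\bar K$.
\end{lemma}

\begin{proof}
Consider the exact sequences
\[
H^{n-1}_{\et}(BS,\Q/\Z)\to H^n_{\et}(BS,\Z(3))\to H^n(BS,\Q(3))\qquad(n=5,6).
\]
Over $\bar K$, we may take a product of projective spaces for $BS$. Its cohomology with
coefficients in $\Q/\Z$ is $\Sym^j\hat S\otimes\Q/\Z$ in degree $2j$, and zero in odd degrees.
By \eqref{eq:delta} and the Hochschild--Serre spectral sequence, the idempotent
$\Delta$ kills the left term. By transfer, the right term injects into
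\[
H^n(BS_{\bar K},\Q(3))=\bigoplus_{j\leq3}\Sym^j\hat S\otimes H^{n-2j}(\bar K,\Q(3-j)).
\]
Using \eqref{eq:delta} again, we see that $\Delta H^5_{\et}(BS,\Z(3))=0$, and that
$\Delta H^6_{\et}(BS,\Z(3))$ injects into $\hat S_1\otimes\hat S_2\otimes\hat S_3\otimes\Q$. The lemma now
follows from \eqref{eq:kahn}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:4.2}]
Suppose that $\ch_j(\xi)=0$ for all $j\leq p+2$. The map $R(G)\to K_0(X)$ is surjective,
by homotopy invariance and localization in equivariant $K$-theory \cite{Tho87}.
Choose a virtual representation mapping to $\xi$, and let
\[
\chi\in\Z[L^3]=\Z[L]\otimes\Z[L]\otimes\Z[L]
\]
be its restriction to $T_1\times T_2\times T_3$. The Chern character of $\chi$ vanishes in
$\Sym^j(L^3)\otimes\Q$ for $j\leq p+2$. Hence $\chi$ lies in the $(p+3)$-rd power of the
augmentation ideal. The operator $\Delta$ projects $\Z[L^3]$ onto $I\otimes I\otimes I$, so
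\[
\Delta\chi\in\sum I^{j_1}\otimes I^{j_2}\otimes I^{j_3},\qquad j_1+j_2+j_3=p+3,\quad j_i\geq1 .
\]
In each term, $j_1=p+1$ or $j_2\geq2$ or $j_3\geq2$. Therefore
\begin{equation}\label{eq:vanish}
\Delta\chi\ \text{ maps to zero in }\ I/I^{p+1}\otimes I/I^2\otimes I/I^2=L'\otimes L\otimes L .
\end{equation}

Let $K$ and $r\colon\Gamma_K\to H$ be as in Lemma~\ref{lemma:3.1}. Let $T_1'$ be the torus
$T'$, with $H$ acting through $(a,b_1)$. We consider the $K$-tori
\[
S=T_{1,r}\times T_{2,r}\times T_{3,r}\ \subset\ S'=T'_{1,r}\times T_{2,r}\times T_{3,r}.
\]
By Proposition~\ref{proposition:2.1}, $\iota$ restricts to an invariant
$\iota_S\in\Delta\Inv^4(S)$.

First, we compute $d(\iota_S)$ in terms of $\chi$. Let $\mathcal P$ be the $H$-torsor over $K$
defined by $r$, with $G$ acting through $H$. Then $(U\times\mathcal P)/H$ is an open subset of a
representation of $S$, and we may take $BS=(U\times\mathcal P)/G$. The projection $BS\to X$ is
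dominant. It pulls $\iota_X$ back to $\iota_S$, and it pulls $\xi$ back to the class of
\[
\chi\in R(S)=\Z[L^3]^{\Gamma_K}.
\]
So $\chi$ represents $n\,d(\iota_S)$ in $\Fil^3K_0(BS)$. Since $\Delta\iota_S=\iota_S$, so does $\Delta\chi$.

The group $I\otimes I\otimes I$ has the basis $([\mu_1]-1)\otimes([\mu_2]-1)\otimes([\mu_3]-1)$, indexed by the
triples $\mu=(\mu_1,\mu_2,\mu_3)$ of nonzero elements of $L$. This basis is permuted by
$\Gamma_K$. Let $K_\mu$ be the fixed field of the stabilizer of $\mu$, and $\cor_\mu$ the
push-forward from $K_\mu$ to $K$. Then there are integers $n_\mu$ such that
\[
\Delta\chi=\sum_\mu n_\mu\cor_\mu\bigl(([\mu_1]-1)([\mu_2]-1)([\mu_3]-1)\bigr),
\]
where $\mu$ runs over finitely many orbit representatives. Taking third Chern classes,
we obtain
\begin{equation}\label{eq:formula}
2n\,d(\iota_S)=2\sum_\mu n_\mu\cor_\mu\bigl(c_1(\mu_1)c_1(\mu_2)c_1(\mu_3)\bigr)
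\quad\text{in } CH^3BS .
\end{equation}

Next, we extend $2n\,\iota_S$ to $S'$. Let $\mu_1'\in L'$ be the class of $[\mu_1]-1$. It is a
character of $T'_{1,r}$, defined over $K_\mu$, which restricts to $\mu_1$. Put
\[
c'=2\sum_\mu n_\mu\cor_\mu\bigl(c_1(\mu_1')c_1(\mu_2)c_1(\mu_3)\bigr)\in\Delta CH^3BS' .
\]
The image of $c'$ in $L'\otimes L\otimes L$ is twice the image of $\Delta\chi$, which is zero by
\eqref{eq:vanish}. By Lemma~\ref{lemma:5.1} for $S'$, we have $c'=d(\iota')$ for some
$\iota'\in\Delta\Inv^4(S')$. By \eqref{eq:formula} and Lemma~\ref{lemma:5.1} for $S$, the
restriction of $\iota'$ to $S$ is $2n\,\iota_S$.

Finally, let $\theta_i\in H^1(K,T_{i,r})$ be the pull-back of $\sigma$ along
$(a,b_i)\circ r\colon\Gamma_K\to V$. For this torsor, we may take $f_i=b_i$. By
Lemma~\ref{lemma:3.2}, $\theta_1$ becomes trivial in $T'_{1,r}$. Hence
\[
2n\,ab_1b_2b_3=2n\,\iota_S(\theta_1,\theta_2,\theta_3)=\iota'(0,\theta_2,\theta_3)=0
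\]
in $H^4(K,\Q/\Z)$. Since $2n$ is prime to $p$ and $H^4(K)$ injects into $H^4(K,\Q/\Z)$, this
contradicts Lemma~\ref{lemma:3.1}.
\end{proof}

\end{document}
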